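\documentclass[12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{theorem*}{Theorem}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\O{\mathcal{O}}
\def\EE{\mathbb{E}}
\def\bd{\mathbf{d}}
\def\bx{\mathbf{x}}
\def\cN{\mathcal{N}}
\def\cE{\mathcal{E}}
\def\fg{\mathfrak{g}}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}

\title{Generic Torelli for complete intersections\\ of arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
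\noindent
Let $X$ be a smooth complex complete intersection of dimension $n\geq 2$. The generic Torelli problem asks whether a very general such $X$ is determined by the Hodge structure on its middle cohomology. We prove that it is, even with rational coefficients, whenever the degrees of the equations that exceed $n2^{n-1}$ add up to at least a constant $D_n$. This constant depends only on the dimension, and no condition is imposed on the codimension or on the remaining equations. In particular, one equation of degree at least $D_n$ suffices. Moreover, generic Torelli holds for all but finitely many of the families of complete intersection surfaces, in all projective spaces together, whose equations have degree at least $5$.
\end{abstract}

\section{Introduction}

We first recall the Torelli problem for hypersurfaces. All varieties are complex. For a smooth hypersurface $X\subset\P^{n+1}$, the Hodge components of $H^n(X,\C)_{\mathrm{prim}}$ are graded pieces of the Jacobian ring, and the differential of the period map is the product of this ring \cite{CG}. Donagi \cite{Do} used the product to rebuild the pieces of lower degree. He deduced that, apart from some series of degrees and dimensions, a very general hypersurface is determined by its Hodge structure. His method, the symmetrizer construction, was developed further in \cite{DG,CoG}, and Green \cite{Gr} treated sufficiently ample hypersurfaces of other varieties. Voisin \cite{Vo} reduced the open cases in projective space to a finite number. For recent progress see \cite{LZ,KT}.

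The same question can be posed for several equations. Fix $n\geq 2$. A \textsf{type} is a sequence of integers $\bd=(d_1\geq\cdots\geq d_c\geq 2)$. A \textsf{complete intersection of type $\bd$} is a smooth $n$--dimensional variety $X\subset\P^{n+c}$ whose ideal is generated by forms $f_1,\ldots,f_c$ of these degrees. We say that \textsf{generic Torelli holds} for $(n,\bd)$ if, for $X$ very general of type $\bd$ and $X'$ arbitrary of type $\bd$, an isomorphism of rational Hodge structures
\begin{equation}\label{eq:hodge}
H^n(X,\Q)_{\mathrm{prim}}\simeq H^n(X',\Q)_{\mathrm{prim}}
\end{equation}
exists only when $X$ and $X'$ are projectively equivalent. This implies the usual statement for polarized integral Hodge structures.

For $c\geq 2$ the local question is settled. The period map is an immersion when the canonical bundle is ample \cite{Pe,Us}, and Flenner \cite{Fl} dealt with the other types. Finiteness of its fibers is proved in \cite{JL}. The global question is less understood. Terasoma \cite{Te} obtained generic Torelli theorems for equations of equal degree, and Konno \cite{Ko} studied general multidegrees. Both extend Donagi's method to a bigraded Jacobian ring, under hypotheses on the type. As far as we know, the problem has remained open for arbitrary types, even for surfaces with an equation of large degree.

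To state our results, we define the \textsf{high degree} of a type as
\[
\|\bd\|_n:=\sum_{l\,:\ d_l>n2^{n-1}}d_l .
\]

\begin{theorem*}[Theorem \ref{theo:main}]
For every $n\geq 2$ there is an integer $D_n$ such that generic Torelli holds for every type $\bd$, of any length, with $\|\bd\|_n\geq D_n$.
\end{theorem*}

\begin{theorem*}[Corollary \ref{cor:main}]
In dimension $n$, generic Torelli holds for every type with $d_1\geq D_n$, and for all but finitely many types with $d_c>n2^{n-1}$. For surfaces, the last condition says that all the degrees are at least $5$.
\end{theorem*}

No divisibility condition or inequality between the degrees is required. For instance, the results apply to a surface cut out by one equation of degree $D_2$ and any number of quadrics, and to a surface cut out by sufficiently many quintics. They do not cover every type: we do not compute $D_n$, and types such as $(2,\ldots,2)$ remain outside their scope.

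The proof uses only the first component of the differential of the period map. Suppose that this component is the same for $X$ and $X'$. A ratio of two linear forms on $X'$ then gives a partially defined operator on the canonical forms of $X$. We move this operator down to forms of lower degree on $X$, where it has to be multiplication by a rational function. A dimension count shows that this function is again a ratio of linear forms. Every estimate in this argument is independent of the codimension.

Section \ref{sec:jac} introduces the Jacobian module and proves these estimates. In Section \ref{sec:compare} we construct the operators and give a criterion for $X$ and $X'$ to be projectively equivalent. In Section \ref{sec:torelli} we verify the criterion and derive the two results above. The last section lists the cases that remain.

\section{The Jacobian module of a complete intersection}\label{sec:jac}

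Let $V$ be a vector space with basis $x_1,\ldots,x_N$, where $N=n+c+1$. Let $S=\Sym V$ and $\P=\mathrm{Proj}\,S$. For $X\subset\P$ of type $\bd$ we set
\[
\delta=d_1\cdots d_c,\qquad s=\sum_{l}(d_l-1),\qquad \kappa=s-n-1 .
\]
Thus $\deg X=\delta$ and $\Omega^n_X=\O_X(\kappa)$. We always assume that $\kappa\geq 2$. The ring $A=S/(f_1,\ldots,f_c)$ is a Cohen--Macaulay domain of dimension $n+1$. We have $A=H^0_*(\O_X)$, and $H^q_*(\O_X)=0$ for $0<q<n$.

Let $\cN=\bigoplus\O_X(d_l)$ be the normal bundle and let $L=\bigoplus A(d_l)$. The \textsf{Jacobian module} $Q$ is the cokernel of
\[
\begin{array}{cccl}
\Jac:&A(1)^N&\longrightarrow&L\\
&\xi&\longmapsto&\Big(\sum_i\xi_i\,\partial f_l/\partial x_i\Big)_{1\leq l\leq c}.
\end{array}
\]
It has minimal generators $y_1,\ldots,y_c$ of degrees $-d_1,\ldots,-d_c$. The Euler field $\bx=(x_1,\ldots,x_N)$ lies in the kernel of $\Jac$, and $H^0_*(T_\P|_X)=A(1)^N/A\bx$. Therefore the normal sequence gives an inclusion $Q_j\subseteq H^1(T_X(j))$. We call
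\begin{equation}\label{eq:product}
Q_0\times A_\kappa\longrightarrow Q_\kappa
\end{equation}
the \textsf{Hodge product} of $X$. Here $Q_0$ is the space of Kodaira--Spencer classes of deformations of the equations, $A_\kappa=H^{n,0}(X)$ and $Q_\kappa\subseteq H^{n-1,1}(X)$. By \cite{Gri}, the map \eqref{eq:product} is, up to sign, the first component of the differential of the period map. Its image spans $Q_\kappa$.

\begin{example}
Applied to \eqref{eq:product}, the symmetrizer construction aims at the piece $Q_{-\kappa}$. For a surface cut out by $c$ quintics we have $\kappa=4c-3$, so this piece is zero for $c\geq 3$. As $c$ increases, $\dim Q_0$ grows polynomially and $\dim A_\kappa$ grows exponentially. For this reason we will lower degrees in $A$ rather than in $Q$.
\end{example}

We write $\alpha(j)=\dim A_j$ and $\beta(j)=\alpha(j)-\alpha(j-1)$. Let $\tau=\tau_1+\cdots+\tau_c$, where the $\tau_l$ are independent random variables and $\tau_l$ is uniform on $\{0,\ldots,d_l-1\}$. Then $\tau$ is symmetric about $s/2$, and its variance is at most $s(d_1+1)/12$. The Hilbert series of $A$ is $\delta\,\EE[t^\tau]/(1-t)^{n+1}$. Hence, for $0\leq j\leq s$,
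\begin{equation}\label{eq:hilb}
\begin{aligned}
\alpha(j)&=\frac{\delta}{n!}\,\EE\big[(j-\tau)_+^n\big]+O(\delta s^{n-1}),\\
\beta(j)&=\frac{\delta}{(n-1)!}\,\EE\big[(j-\tau)_+^{n-1}\big]+O(\delta s^{n-2}).
\end{aligned}
\end{equation}
The implied constants, and all constants called $C$, depend only on $n$.

Two further functions will measure our error terms. Let $\Omega_A^p$ be the $p$--th exterior power of the module of K\"ahler differentials of $A$, with $\deg dx_i=1$. We define
\[
w(i)=\dim(\Omega_A^{n-1})_i+\dim(\Omega_A^{n})_i,\qquad
\mu(j)=\dim\{e\in A_{\kappa+j}: eQ_{-j}=0\}.
\]
Note that $w(i)=0$ for $i\leq 0$.

\subsection{Differential forms on the cone}

The sheaf $\cE$ associated to $\Omega_A^1$ is locally free, contains $\Omega_X^1$ as a subbundle, and fits in an exact sequence
\begin{equation}\label{eq:cone}
0\longrightarrow\cN^*\longrightarrow\O_X(-1)^N\longrightarrow\cE\longrightarrow 0 .
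\end{equation}
Dualizing, we get $H^1_*(\cE^*)=Q$, and the class of \eqref{eq:cone} is $\pm(y_1,\ldots,y_c)$. For $1\leq p\leq n$ consider the Koszul complex of free $A$--modules
\begin{equation}\label{eq:koszul}
0\to\Sym^pL^*\to\Sym^{p-1}L^*\otimes A(-1)^N\to\cdots\to\textstyle\bigwedge^p\big(A(-1)^N\big).
\end{equation}
Its cokernel is $\Omega_A^p$, and its sheafification resolves $\bigwedge^p\cE$. So its higher homology has finite length. Since $p<\operatorname{depth}A$, the complex is a resolution by the acyclicity lemma \cite{PS}. In particular $\operatorname{depth}\Omega_A^p\geq 1$, and $w$ is nondecreasing. The use of these complexes in the next lemma follows \cite{CGGH,Fl}.

\begin{lemma}\label{lemma:forms}
For $i\leq\kappa$ we have
\[
h^0(T_X(\kappa+i))\leq\dim(\Omega_A^{n-1})_i,\qquad
\dim\{e\in A_{\kappa+i}:eQ_0=0\}\leq\dim(\Omega_A^{n})_i .
\]
In particular, $H^0(T_X(j))=0$ for $j\leq\kappa$, and $\mu(1)=0$.
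\end{lemma}
\begin{proof}
Split the sheafification of \eqref{eq:koszul} into short exact sequences. Since $H^q_*(\O_X)=0$ for $0<q<n$, we obtain an exact sequence
\[
0\longrightarrow\Omega_A^p\longrightarrow H^0_*\big(\textstyle\bigwedge^p\cE\big)\overset{\partial}{\longrightarrow}H^p_*(\Sym^p\cN^*).
\]
Up to a nonzero constant, $\partial$ is contraction with the $p$--th power of the class of \eqref{eq:cone}. For $p=n-1$ the last term is zero. Since $T_X(\kappa)\simeq\Omega_X^{n-1}\subset\bigwedge^{n-1}\cE$, this gives the first inequality.

Let $p=n$, and view $e\in A_{\kappa+i}$ as a section of $\Omega_X^n(i)\subset(\bigwedge^n\cE)(i)$. Each component of $\partial e$ is a multiple of the contraction of $e$ with some product $y_{l_1}\cdots y_{l_n}$. It lies in
\[
H^n(\O_X(i-b))=(A_{\kappa-i+b})^*,\qquad b=d_{l_1}+\cdots+d_{l_n}.
\]
If $eQ_0=0$, then $A_{d_{l_1}}$ annihilates $ey_{l_1}$, and hence this component. Since $\kappa-i+b\geq d_{l_1}$, the component is zero. Thus $e\in(\Omega_A^n)_i$.

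The last assertions follow from $(\Omega_A^p)_i=0$ for $i<p$ and from $Q_0=A_1Q_{-1}$.
\end{proof}

The number of generators of $\Omega_A^p$ grows with the codimension. However, its relations compensate for this growth.

\begin{lemma}\label{lemma:w}
For $i\geq 1$ and every real $\lambda$ with $1\leq\lambda\leq s$,
\[
w(i)\leq C\delta\, i^n\qquad\text{and}\qquad w(i)\leq C\delta s^n\,\EE\big[\exp(\lambda(i-\tau)/s)\big].
\]
\end{lemma}
\begin{proof}
Let $0<t<1$, $\theta_l=t-t^{d_l}$ and $\theta=\sum\theta_l$. By \eqref{eq:koszul}, the Hilbert series of $\Omega_A^p$ is that of $A$ multiplied by the coefficient of $z^p$ in
\[
\frac{(1+zt)^N}{\prod_l(1+zt^{d_l})}=(1+zt)^{n+1}\prod_l\Big(1+\frac{z\theta_l}{1+zt^{d_l}}\Big).
\]
On the circle $|z|=1/(2+2\theta)$ this function has modulus at most $(3/2)^{n+1}\exp(1)$. By Cauchy's estimate, the coefficient is at most $C(1+\theta)^n$. Since $w$ is nondecreasing, $w(i)t^i/(1-t)\leq\sum_jw(j)t^j$. Therefore
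\begin{equation}\label{eq:w}
w(i)\leq C\delta\,t^{-i}(1-t)^{-n}(1+\theta)^n\,\EE[t^\tau].
\end{equation}
By convexity, $\EE[t^{\tau_l}]\leq(1+t^{d_l-1})/2\leq 1-\theta_l/2$. So $\EE[t^\tau]\leq\exp(-\theta/2)$, and the product of the last two factors of \eqref{eq:w} is bounded in terms of $n$. Taking $t=\exp(-1/i)$ gives the first inequality. For the second, take $t=\exp(-\lambda/s)$ and use that $\theta\leq\lambda$ and $1-t\geq\lambda/(2s)$.
\end{proof}

\subsection{General complete intersections}

We now establish two properties of the Jacobian module of a general $X$. Both come from a degeneration to a union of linear spaces.

\begin{lemma}\label{lemma:degen}
Let $Z$ be a projective space or a general complete intersection, of dimension $r+1\geq 2$ and with canonical bundle $\O_Z(\kappa_Z)$. Let $Z_0$ be a general hyperplane section, with coordinate ring $B$. Let $\xi$ be a vector field on the ambient space of $Z$ with coefficients in $B_{j+1}$, where $j\leq\kappa_Z$. If $\xi$ sends the equations of $Z$ to $0\in B$, then $\xi\in B_j\bx$. In particular, if $r\geq 2$, then $H^0(Z_0,\Omega_Z^r(i))=0$ for $i\leq 0$.
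\end{lemma}
\begin{proof}
Let $x_0=0$ be the hyperplane. The solutions $\xi$ form the kernel of a linear map between spaces of constant dimension, and this kernel always contains $B_j\bx$. By semicontinuity it is enough to treat one set of equations that forms a regular sequence with $x_0$. We take the equations
\[
\textstyle\prod_i\ell_{l,i}+x_0h_l ,
\]
where the linear forms $\ell_{l,i}$ and the forms $h_l$ are general and do not involve $x_0$. Then $B$ is reduced. The components of $Z_0$ are the spaces $\Lambda\simeq\P^r$ obtained by setting one factor $\ell_{l,i_l}$ equal to zero for each $l$. The remaining factors cut out $s_Z:=\kappa_Z+r+2$ hyperplanes in general position on $\Lambda$. The coefficients of $\xi$ have degree at most $s_Z-r-1$.

Let $\xi_0$ be the coefficient of $\partial/\partial x_0$, and let $g_l=\prod_{i\neq i_l}\ell_{l,i}$. On $\Lambda$ we have
\[
g_l\,\xi(\ell_{l,i_l})+\xi_0h_l=0\qquad\text{for all } l .
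\]
Hence $\xi_0|_\Lambda$ vanishes on the $s_Z$ hyperplanes, and so it is zero. It follows that $\xi_0=0$, and that $\xi(\ell_{l,i})$ vanishes on every component on which $\ell_{l,i}$ vanishes. Each of the $s_Z$ hyperplanes is the intersection of $\Lambda$ with another component. Thus $\xi$ is tangent to the cone over $\Lambda$ and to the cones over these hyperplanes.

We claim that a homogeneous field on $\C^{r+1}$, with coefficients of degree at most $b-r-1$ and tangent to $b$ hyperplanes in general position, is everywhere proportional to $\bx$. This fact about generic arrangements is known (compare \cite{RT}), and we prove it by induction on $r$. The case $r=0$ is trivial. For $r\geq 1$, the induction hypothesis applies on each hyperplane, with $b-1$ in place of $b$. So the forms $\xi_ix_k-\xi_kx_i$ vanish on $b$ hyperplanes. Their degree is at most $b-r<b$, so they are zero.

By the claim, $\xi_ix_k=\xi_kx_i$ in $B$ for all $i,k$. Since $\operatorname{depth}B\geq 2$, we get $\xi\in B_j\bx$. The last assertion follows from $\Omega_Z^r\simeq T_Z(\kappa_Z)$ and the Euler sequence, because $H^1_*(\O_{Z_0})=0$ for $r\geq 2$.
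\end{proof}

We say that $X$ is \textsf{admissible} if it has the following two properties.
\begin{itemize}
\item[(A1)] For general $x\in V$, the map $x:Q_{j-1}\to Q_j$ is injective for all $j\leq\kappa$.
\item[(A2)] For $1\leq k\leq c$ and $1\leq j\leq d_k$,
\[
\mu(j)\leq j\binom{j+k-1}{k}\binom{n+k}{n}\,\frac{\delta}{d_1\cdots d_k}\binom{2s+n-1}{n-1}.
\]
\end{itemize}

\begin{proposition}\label{prop:adm}
A general complete intersection of type $\bd$ is admissible.
\end{proposition}
\begin{proof}
Let $v\in L_{j-1}$ with $xv=\Jac(\xi)$ and $j\leq\kappa$. By Lemma \ref{lemma:degen} for $Z=X$, we can write $\xi=b\bx+x\xi'$. Then $xv=x\Jac(\xi')$, so $v=\Jac(\xi')$. This proves (A1).

For (A2), let $Y$ be the smooth variety of dimension $n+k$ defined by $f_{k+1},\ldots,f_c$. Let $e\in A_{\kappa+j}$ with $eQ_{-j}=0$. For $l\leq k$ we have $x^{d_l-j}ey_l=0$ in $Q_\kappa$, so $ey_l=0$ by (A1). The conormal bundle of $X$ in $Y$ is $\mathcal M=\bigoplus_{l\leq k}\O_X(-d_l)$, and the class of the conormal sequence is $\pm(y_1,\ldots,y_k)$. This sequence induces a filtration of $\Omega_Y^n(j)|_X$ with quotients
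\[
\textstyle\bigwedge^q\mathcal M\otimes\Omega_X^{n-q}(j),\qquad q\geq 0 .
\]
The element $e$ is a section of the quotient with $q=0$. The first obstruction to lifting it is $\pm(ey_1,\ldots,ey_k)=0$. For $q\geq 2$ the twists that occur are negative, so the quotients have no $H^1$ by Akizuki--Nakano vanishing. Hence $e$ lifts, and
\[
\mu(j)\leq h^0(X,\Omega_Y^n(j)).
\]

Choose general coordinates and let $Y_i=Y\cap\{x_1=\cdots=x_i=0\}$. We specialize $f_l$ to $x_l^{d_l}$ for $l\leq k$, keeping $Y$ fixed. The structure sheaf of the limit is filtered by the sheaves $\O_{Y_k}(-|a|)$, where $a\in\mathbb N^k$ and $a_l<d_l$. By semicontinuity,
\begin{equation}\label{eq:sum}
h^0(X,\Omega_Y^n(j))\leq\sum_a h^0\big(Y_k,\Omega_Y^n(j-|a|)\big).
\end{equation}
Let $i\leq 0$. The map $H^0(Y_k,\Omega_Y^n(i))\to H^0(Y_k,\Omega_{Y_k}^n(i))$ is injective, because $H^0(\Omega_{Y_k}^{n-q}(i-q))=0$ for $q\geq 1$. It factors through $H^0(Y_k,\Omega^n_{Y_{k-1}}(i))$, which is zero by Lemma \ref{lemma:degen}. Thus $H^0(Y_k,\Omega_Y^n(i))=0$.

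It follows that at most $\binom{j+k-1}{k}$ terms of \eqref{eq:sum} are nonzero. By restriction to $Y_{k+1}$, each of them is at most $j\,h^0(Y_{k+1},\Omega_Y^n(j))$. Choose $n+k$ sections of $\Omega^1_Y(2)$ that form a basis at the generic point of $Y_{k+1}$. Wedging with their $k$--fold products embeds $\Omega_Y^n(j)|_{Y_{k+1}}$ in $\binom{n+k}{n}$ copies of $\O_{Y_{k+1}}(b)$, where
\[
b=\kappa-(d_1+\cdots+d_k)+2k+j\leq 2s .
\]
Finally, $Y_{k+1}$ is a complete intersection of dimension $n-1$, so
\[
h^0(\O_{Y_{k+1}}(b))\leq\frac{\delta}{d_1\cdots d_k}\binom{2s+n-1}{n-1}.\qedhere
\]
\end{proof}

\section{Complete intersections with the same Hodge product}\label{sec:compare}

In this section $X$ and $X'$ are admissible complete intersections of the same type, and $\Pic X$ is generated by $\O_X(1)$. Objects attached to $X'$ carry a prime. We assume that the Hodge products are isomorphic. In other words, we fix identifications
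\[
Q_0=Q_0',\qquad A_\kappa=A'_\kappa,\qquad Q_\kappa=Q'_\kappa
\]
under which the two maps \eqref{eq:product} agree. No other graded pieces are identified.

Fix a linear form $x'\in V'$ that satisfies (A1) and for which $A'/(x')$ is a domain. We define
\[
E_\kappa=x'A'_{\kappa-1},\qquad E_a=\{u\in A_a: uA_{\kappa-a}\subseteq E_\kappa\}\quad(0\leq a\leq\kappa).
\]
The subspace $E_\kappa\subset A_\kappa$ has codimension $\beta(\kappa)>0$, so $E_0=0$. Spaces of multiples of a linear form were also used in \cite{Vo} to study polynomial structures on Jacobian rings. For $z\in V'$ we consider the map
\[
\begin{array}{cccl}
\phi_z:&E_\kappa&\longrightarrow&A_\kappa\\
&x'\eta&\longmapsto&z\eta .
\end{array}
\]
For $r\in Q'_{-1}$ we write $t_{z,r}=zr\in Q_0$. These elements span $Q_0$. Computing in $Q'$, we see that for $u\in E_\kappa$ and $v,z\in V'$,
\begin{equation}\label{eq:sym}
t_{v,r}\,\phi_z(u)=t_{z,r}\,\phi_v(u),\qquad\phi_{x'}(u)=u .
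\end{equation}

\begin{example}
If $X=X'$ and the identifications are the identity maps, then $E_a=x'A_{a-1}$ and $\phi_z$ is multiplication by $z/x'$. In particular, $E_1\neq 0$. Proposition \ref{prop:linear} shows that, conversely, $E_1\neq 0$ forces $X\simeq X'$.
\end{example}

\subsection{Lowering the degree}

The following lemma controls the failure of $\phi_z$ to be $A$--linear.

\begin{lemma}\label{lemma:defect}
Let $j\geq 1$, $g_1,g_2\in A_j$ and $u_1,u_2\in E_\kappa$ with $g_1u_1=g_2u_2$. Then $e=g_1\phi_z(u_1)-g_2\phi_z(u_2)$ satisfies $eQ_{-j}=0$. In particular, $e=0$ if $j=1$.
\end{lemma}
\begin{proof}
Write $u_i=x'\eta_i$. Let $y\in Q_{-j}$ and put $t_i=g_iy\in Q_0=Q_0'$. Consider $\zeta=t_1\eta_1-t_2\eta_2\in Q'_{\kappa-1}$. Since the Hodge products agree,
\[
x'\zeta=t_1u_1-t_2u_2=(g_1u_1-g_2u_2)y=0 .
\]
By (A1) for $X'$ we get $\zeta=0$. Hence $ey=t_1\phi_z(u_1)-t_2\phi_z(u_2)=z\zeta=0$. The last assertion holds because $\mu(1)=0$.
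\end{proof}

\begin{lemma}\label{lemma:extend}
Let $0\leq a\leq\kappa$.
\begin{enumerate}
\item For $u\in E_a$ and $z\in V'$ there is a unique $\phi_z(u)\in A_a$ with $\phi_z(gu)=g\phi_z(u)$ for all $g\in A_{\kappa-a}$. It is bilinear in $(z,u)$, it is compatible with multiplication by $A$ in degrees at most $\kappa$, and \eqref{eq:sym} holds in $Q_a$.
\item Let $z\in V'\setminus\C x'$ and $u,v\in A_a$. If $t_{z,r}u=t_{x',r}v$ for all $r\in Q'_{-1}$, then $u\in E_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Uniqueness holds because $A$ is a domain, and it implies the linearity statements. We prove existence by descending induction on $a$. For $u\in E_a$ with $a<\kappa$ we have
\[
x_i\phi_z(x_ku)=x_k\phi_z(x_iu)\qquad\text{for all } i,k .
\]
Indeed, for $a=\kappa-1$ this is Lemma \ref{lemma:defect}, and for smaller $a$ both sides equal $\phi_z(x_ix_ku)$. Since $\operatorname{depth}A\geq 2$, there is $v\in A_a$ with $\phi_z(x_iu)=x_iv$ for all $i$. We set $\phi_z(u)=v$. The identity \eqref{eq:sym} holds after multiplication by $x^{\kappa-a}$ for any $x\in V$, so it holds by (A1).

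(2) Let $g\in A_{\kappa-a}$, and regard $u_1=gu$ and $v_1=gv$ as elements of $A'_\kappa$. Then $t_{z,r}u_1=t_{x',r}v_1$ in $Q'_\kappa$. So $zu_1-x'v_1\in A'_{\kappa+1}$ annihilates $Q'_{-1}$, and it is zero by Lemma \ref{lemma:forms} for $X'$. Since $A'/(x')$ is a domain, $u_1\in x'A'_{\kappa-1}$.
\end{proof}

The definition of $E_a$ involves every form of degree $\kappa-a$. The next proposition shows that it suffices to test a few monomials in two variables.

\begin{proposition}\label{prop:descent}
Let $j\geq 1$ and $0\leq a\leq\kappa$ with $a\equiv\kappa\pmod j$. Then
\[
\alpha(a)-\dim E_a\leq\beta(\kappa)+\frac{\kappa-a}{j}\big(\beta(\kappa)+\mu(j)\big).
\]
\end{proposition}
\begin{proof}
Let $M=(\kappa-a)/j$, let $x,y\in V$ be general, and fix $z\in V'\setminus\C x'$. For $u\in A_a$ put
\[
u_i=x^{j(M-i)}y^{ji}u\in A_\kappa,\qquad 0\leq i\leq M .
\]
The requirement that all $u_i$ lie in $E_\kappa$ imposes at most $(M+1)\beta(\kappa)$ linear conditions on $u$. Assume that they hold. Since $y^ju_{i-1}=x^ju_i$, Lemma \ref{lemma:defect} shows that the equalities
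\[
y^j\phi_z(u_{i-1})=x^j\phi_z(u_i),\qquad 1\leq i\leq M,
\]
impose at most $M\mu(j)$ further linear conditions. If these also hold, then $y^{jM}\phi_z(u_0)=x^{jM}\phi_z(u_M)$. Since $x,y$ is a regular sequence in $A$, we get $\phi_z(u_0)=x^{jM}v$ for some $v\in A_a$. By \eqref{eq:sym},
\[
x^{jM}(t_{z,r}u-t_{x',r}v)=0\quad\text{in }Q_\kappa\text{, for all } r\in Q'_{-1}.
\]
Now (A1) and Lemma \ref{lemma:extend}(2) give $u\in E_a$.
\end{proof}

\subsection{Rationality of the operators}

Once $E_a$ is large in a sufficiently low degree, it consists of the multiples of a single form.

\begin{proposition}\label{prop:rational}
Let $0\leq a\leq\kappa$, and assume that $\dim E_a>2w(2a-\kappa)$. Then there are an integer $1\leq m\leq a$ and a nonzero $q\in E_m$ such that
\[
E_a=qA_{a-m}\qquad\text{and}\qquad\alpha(\kappa-1)-\alpha(\kappa-m)\leq w(m).
\]
\end{proposition}
\begin{proof}
Choose a linear section $t\mapsto\tilde t$ of $L_0\to Q_0$. Fix $z\in V'$ and $r\in Q'_{-1}$. Let $u\in E_b$ with $b\leq\kappa$. By \eqref{eq:sym}, there is $\xi(u)\in H^0(T_\P|_X(b))$ with
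\begin{equation}\label{eq:lift}
\Jac\xi(u)=u\,\tilde t_{z,r}-\phi_z(u)\,\tilde t_{x',r}.
\end{equation}
It is unique, because $H^0(T_X(b))=0$. We put
\[
\sigma_{z,r}(u)=\big(\phi_z(u),\xi(u)\big)\in H^0(\mathcal F(b)),\qquad\mathcal F=\O_X\oplus T_\P|_X .
\]
By uniqueness, $\sigma_{z,r}$ is $A$--linear in degrees at most $\kappa$, and it depends polynomially on $(z,r)$.

We claim that, for $u\in E_b$ and $b'\leq\kappa$, the subspace
\begin{equation}\label{eq:prop}
\{u'\in E_{b'}: u\,\sigma_{z,r}(u')=u'\sigma_{z,r}(u)\}
\end{equation}
has codimension at most $w(b+b'-\kappa)$ in $E_{b'}$. For $v\in V'$ and $r'\in Q'_{-1}$, three applications of \eqref{eq:sym} give
\[
t_{v,r'}\,u\,\phi_z(u')=t_{x',r'}\,\phi_v(u)\,\phi_z(u')=t_{z,r'}\,\phi_v(u)\,u'=t_{v,r'}\,\phi_z(u)\,u' .
\]
Hence $u\phi_z(u')-u'\phi_z(u)$ annihilates $Q_0$. When this element is zero, \eqref{eq:lift} shows that $u\xi(u')-u'\xi(u)\in H^0(T_X(b+b'))$. The claim now follows from Lemma \ref{lemma:forms}.

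Take $b=b'=a$. By hypothesis, the subspaces \eqref{eq:prop} attached to any two nonzero elements of $E_a$ have a nonzero intersection. Therefore the rational section $\rho_{z,r}=\sigma_{z,r}(u)/u$ of $\mathcal F$ does not depend on $u\in E_a\setminus\{0\}$.

Let $\Delta$ be the smallest effective divisor that bounds the poles of all the $\rho_{z,r}$. We have $\Delta\leq\operatorname{div}(u)$ for every nonzero $u\in E_a$. Having a smaller pole along a given component of $\Delta$ is a proper closed condition on $(z,r)$. Thus $\Delta$ is the polar divisor of $\rho_{z,r}$ for general $(z,r)$. By the assumption on $\Pic X$, we have $\Delta=\operatorname{div}(q)$ for some $q\in A_m$ with $0\leq m\leq a$. In particular, $E_a\subseteq qA_{a-m}$.

The sections $q\rho_{z,r}$ are regular, and their first component $p_z\in A_m$ does not depend on $r$. Multiplying \eqref{eq:lift} by $q/u$, we get $t_{z,r}q=t_{x',r}p_z$ in $Q_m$. By Lemma \ref{lemma:extend}(2), $q\in E_m$. Hence $m\geq 1$, $E_a=qA_{a-m}$ and $\sigma_{z,r}(q)=q\rho_{z,r}$.

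Finally, apply the claim with $u=q$, $b'=\kappa$ and $(z,r)$ general. The space \eqref{eq:prop} has dimension at least $\alpha(\kappa-1)-w(m)$. For every $u'$ in it, $u'\rho_{z,r}=\sigma_{z,r}(u')$ is regular, so $u'\in qA_{\kappa-m}$. This proves the inequality.
\end{proof}

\subsection{Recovery of the equations}

Let $F=\bigoplus S(d_l)$, so that the tuple $f=(f_1,\ldots,f_c)$ lies in $F_0$. Let $G$ be the connected algebraic group acting on $F_0$ that is generated by $\mathrm{GL}(V)$ and by the graded automorphisms of the $S$--module $F$. Let $\fg$ be its Lie algebra. Tuples in the same orbit define projectively equivalent varieties, and
\begin{equation}\label{eq:orbit}
\fg f=\ker(F_0\to Q_0).
\end{equation}
By Lemma \ref{lemma:forms}, the sequence
\begin{equation}\label{eq:res}
0\longrightarrow A\overset{\bx}{\longrightarrow}A(1)^N\longrightarrow L\longrightarrow Q\longrightarrow 0
\end{equation}
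is exact in degrees at most $\kappa$. So $\dim\fg f$ depends only on $n$ and $\bd$.

The proof below combines the symmetrizer construction with the linear argument of Mather--Yau type from \cite{Do}. Let $M$ be a graded $S$--module such that $\Ext^0_S(\C,M)$ and $\Ext^1_S(\C,M)$ vanish in all degrees $j<b$. By the Koszul complex, for these $j$,
\begin{equation}\label{eq:symm}
M_j=\{(m_i)\in M_{j+1}^N: x_im_k=x_km_i\text{ for all } i,k\}.
\end{equation}
Hence an isomorphism between two such modules in degrees $b$ and $b+1$, compatible with multiplication by $V$, extends to all degrees at most $b+1$.

\begin{proposition}\label{prop:linear}
If $E_1\neq 0$, then $f$ and $f'$ lie in the same $G$--orbit.
\end{proposition}
\begin{proof}
Let $0\neq q\in E_1$. By dimension, $E_\kappa=qA_{\kappa-1}$. So there is an isomorphism $\psi:A'_{\kappa-1}\to A_{\kappa-1}$ with $x'\eta=q\psi(\eta)$. Applying $\phi_z$, we get
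\[
z\eta=\phi_z(q)\,\psi(\eta)\qquad\text{for all } z\in V',\ \eta\in A'_{\kappa-1}.
\]
Thus $z\mapsto\phi_z(q)$ is injective, and hence it is an isomorphism $V'\to V$. We use it to identify $S'$ with $S$. By \eqref{eq:symm}, our isomorphisms in degrees $\kappa-1$ and $\kappa$ extend to an $S$--linear isomorphism from $A'$ to $A$ in degrees at most $\kappa$. It sends $1$ to a nonzero scalar. So, up to this scalar, the identification $A'_\kappa=A_\kappa$ commutes with the two projections from $S_\kappa$.

By (A1), the kernel of $Q_0\otimes V\to Q_1$ consists of the tensors $\sum t_i\otimes x_i$ with $\sum t_i\cdot(x_ig)=0$ in $Q_\kappa$ for all $g\in S_{\kappa-1}$. The same description holds for $Q'$. Hence $Q'$ and $Q$ are isomorphic in degrees $0$ and $1$.

We check that \eqref{eq:symm} applies to $Q$, and likewise to $Q'$, with $b=0$. Let $j<0$. By (A1), $\Ext^0_S(\C,Q)_j=0$. Since $\operatorname{depth}A\geq 3$ and $\kappa\geq 2$, the sequence \eqref{eq:res} gives injections
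\[
\Ext^1_S(\C,Q)_j\hookrightarrow\Ext^2_S\big(\C,A(1)^N/A\bx\big)_j\hookrightarrow\Ext^3_S(\C,A)_j .
\]
The module $\Ext^3_S(\C,A)$ is zero for $n\geq 3$, and it is concentrated in degree $\kappa$ for $n=2$. So the last term vanishes, and $Q'$ and $Q$ are isomorphic in all degrees at most $1$.

The module $F$ is a minimal free cover of both $Q$ and $Q'$. So this isomorphism lifts to a graded automorphism $\gamma$ of $F$. By \eqref{eq:orbit}, $\fg f=\gamma(\fg f')=\fg(\gamma f')$. Consider the tuples $f_\lambda=(1-\lambda)f+\lambda\gamma f'$ for $\lambda\in\C$. We have $\fg f_\lambda\subseteq\fg f$, with equality on a cofinite set $U\subseteq\C$ that contains $0$ and $1$. Since $\fg$ contains the scalars, $\gamma f'-f\in\fg f=\fg f_\lambda$ for $\lambda\in U$. Thus the connected family $(f_\lambda)_{\lambda\in U}$ is everywhere tangent to orbits of constant dimension. Such a family lies in a single orbit by \cite[Lemma 3.1]{Ma}.
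\end{proof}

\section{Torelli theorems}\label{sec:torelli}

\subsection{Variational Torelli}

We now apply the estimates of Section \ref{sec:jac} to show that the integer $m$ of Proposition \ref{prop:rational} equals $1$.

\begin{theorem}\label{theo:var}
For every $n\geq 2$ there is an integer $D_n>n2^{n-1}$ with the following property. Let $\|\bd\|_n\geq D_n$, and let $X$ and $X'$ be admissible of type $\bd$, with $\Pic X$ generated by $\O_X(1)$. If their Hodge products are isomorphic, then their equations lie in the same $G$--orbit. In particular, $X$ and $X'$ are projectively equivalent.
\end{theorem}
\begin{proof}
Note that $s\geq\|\bd\|_n/2$, so $\kappa\geq 2$ if $D_n$ is large. Suppose that no such $D_n$ exists. By Proposition \ref{prop:linear}, there is a sequence of pairs $(X,X')$ as in Section \ref{sec:compare} with $E_1=0$ and $\|\bd\|_n\to\infty$. All limits below are taken along this sequence, and inequalities are meant for all but finitely many of its terms. The letter $\gamma$ denotes positive constants that do not depend on the term. We have $s\to\infty$ and, by \eqref{eq:hilb}, $\beta(\kappa)=O(\delta s^{n-1})$.

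After passing to a subsequence, $d_1/s$ tends to a limit $p$, and one of the following holds.
\begin{itemize}
\item[(i)] $d_1\to\infty$. We put $j=\lfloor\sqrt{d_1}\rfloor$. By (A2) with $k=1$, $\mu(j)=O(\delta s^{n-1})$.
\item[(ii)] $d_1$ is bounded. Then the number $k$ of degrees larger than $n2^{n-1}$ tends to infinity. We put $j=n2^{n-1}+1\leq d_k$. Since $d_1\cdots d_k\geq 2^k$, (A2) gives $\mu(j)=o(\delta s^{n-1})$.
\end{itemize}
In both situations $j=o(s)$. In situation (i), Proposition \ref{prop:descent} gives
\begin{equation}\label{eq:dense}
\alpha(a)-\dim E_a=o(\delta s^n)\qquad\text{for } 0\leq a\leq\kappa,\ a\equiv\kappa\!\!\pmod j .
\end{equation}
We will find a degree $a$ to which Proposition \ref{prop:rational} applies, such that along a subsequence the resulting integer $m$ satisfies
\begin{equation}\label{eq:goal}
m\leq s/4\qquad\text{and}\qquad w(m)=o(m\,\delta s^{n-1}).
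\end{equation}
Since $n\geq 2$, the first bound of Lemma \ref{lemma:w} gives \eqref{eq:goal} whenever $m=o(s)$.

\medskip
\noindent\textsf{Case $p>0$.} We are in situation (i). With probability at least $1/4$ we have $\tau_1\leq(d_1-1)/4$. Independently, $\tau-\tau_1$ is at most its mean with probability at least $1/2$. So $\tau\leq s/2-(d_1-1)/4$ with probability at least $1/8$. By \eqref{eq:hilb},
\begin{equation}\label{eq:slope}
\beta(i)\geq\gamma\delta s^{n-1}\qquad\text{for }(1/2-p/8)s\leq i\leq s .
\end{equation}
Let $a$ be the largest integer with $a\leq\kappa/2$ and $a\equiv\kappa\pmod j$. Then $a/s\to 1/2$, so $\alpha(a)\geq\gamma\delta s^n$ by \eqref{eq:slope}. By \eqref{eq:dense}, $\dim E_a>0=2w(2a-\kappa)$. Thus Proposition \ref{prop:rational} applies, and \eqref{eq:dense} becomes
\[
\alpha(a)-\alpha(a-m)=o(\delta s^n).
\]
By \eqref{eq:slope} this forces $m=o(s)$, and \eqref{eq:goal} follows.

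\medskip
\noindent\textsf{Case $p=0$.} The variance of $\tau/s$ tends to zero, so $\tau/s\to 1/2$ in probability. By \eqref{eq:hilb}, uniformly for $0\leq i\leq s$,
\begin{equation}\label{eq:limit}
\frac{\alpha(i)}{\delta s^n}=\frac{(i/s-1/2)_+^n}{n!}+o(1),\qquad
\frac{\beta(\kappa)}{\delta s^{n-1}}=\frac{2^{1-n}}{(n-1)!}+o(1).
\end{equation}
Let $\varepsilon>0$ and $i\leq(1/2-\varepsilon)s$. For each fixed $\lambda\geq 1$, the second bound of Lemma \ref{lemma:w} gives $\limsup w(i)/(\delta s^n)\leq C\exp(-\lambda\varepsilon)$. Letting $\lambda\to\infty$, we obtain
\begin{equation}\label{eq:small}
w(i)=o(\delta s^n)\qquad\text{for } i\leq(1/2-\varepsilon)s .
\end{equation}
Now fix $0<\varepsilon<1/4$ such that
\begin{equation}\label{eq:threshold}
\frac{(1/4-\varepsilon)^n}{n!}>\frac{1/4+\varepsilon}{n2^{n-1}+1}\cdot\frac{2^{1-n}}{(n-1)!}.
\end{equation}
This is possible because the inequality holds for $\varepsilon=0$. Choose $a\equiv\kappa\pmod j$ with $a/s\to 3/4-\varepsilon$. Then $\dim E_a\geq\gamma\delta s^n$. In situation (i) this follows from \eqref{eq:dense} and \eqref{eq:limit}. In situation (ii) it follows from Proposition \ref{prop:descent}, \eqref{eq:limit} and \eqref{eq:threshold}.

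On the other hand, $(2a-\kappa)/s\to 1/2-2\varepsilon$, so $w(2a-\kappa)=o(\delta s^n)$ by \eqref{eq:small}. Thus Proposition \ref{prop:rational} applies, and $\alpha(a-m)=\dim E_a\geq\gamma\delta s^n$. By \eqref{eq:limit} we get $a-m\geq s/2$, and so $m\leq s/4$. Pass to a subsequence along which $m/s$ converges. If the limit is zero, \eqref{eq:goal} was noted above. If it is positive, \eqref{eq:goal} follows from \eqref{eq:small}.

\medskip
This establishes \eqref{eq:goal} in both cases. Since $\tau\leq s/2$ with probability at least $1/2$, we have $\beta(i)\geq\gamma\delta s^{n-1}$ for $2s/3\leq i\leq s$. As $\kappa-m\geq 2s/3$, Proposition \ref{prop:rational} yields
\[
\gamma(m-1)\,\delta s^{n-1}\leq\alpha(\kappa-1)-\alpha(\kappa-m)\leq w(m)=o(m\,\delta s^{n-1}).
\]
Hence $m=1$ for all but finitely many terms. This contradicts $E_1=0$.
\end{proof}

\subsection{Generic Torelli}

The passage from Theorem \ref{theo:var} to Hodge structures is standard (see \cite{CDT} and \cite[Section 1.1]{Vo}). We include it because $X'$ is not assumed to be admissible in the final statement. We use three published results.
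\begin{itemize}
\item For a complete intersection of dimension $n\geq 2$ with $\kappa>0$, the map $H^1(T_X)\to\operatorname{Hom}(H^{n,0},H^{n-1,1})$ is injective \cite{Pe,Us}.
\item For a very general such $X$, the group $\Pic X$ is generated by $\O_X(1)$. This is the Lefschetz theorem for $n\geq 3$, and the Noether--Lefschetz theorem for $n=2$ \cite{De}.
\item For a polarizable integral variation of Hodge structure on a smooth algebraic variety, the locus where some flat translate of a given Hodge class remains a Hodge class is a closed algebraic subset \cite{CDK}.
\end{itemize}

\begin{theorem}\label{theo:main}
Let $n\geq 2$ and $\|\bd\|_n\geq D_n$. Let $X$ be a very general complete intersection of dimension $n$ and type $\bd$, and let $X'$ be any complete intersection of the same dimension and type. If the rational Hodge structures $H^n(X,\Q)_{\mathrm{prim}}$ and $H^n(X',\Q)_{\mathrm{prim}}$ are isomorphic, then $X$ and $X'$ are projectively equivalent.
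\end{theorem}
\begin{proof}
Let $U\subset F_0$ be the open set of tuples that define complete intersections of type $\bd$. By \eqref{eq:orbit} and \eqref{eq:res}, all $G$--orbits in $U$ have the same dimension $g$. Let $O\subset U\times U$ be the constructible set of pairs that lie in one orbit.

By \cite{CDK}, the pairs $(f,f')$ that admit an isomorphism \eqref{eq:hodge} form a countable union of irreducible closed subvarieties $\Gamma\subseteq U\times U$, which are components of Hodge loci. Each $\Gamma$ is stable under $G\times G$, since $G$ is connected and the variation of Hodge structure is $G$--equivariant. It is enough to show that $\Gamma\setminus O$ does not dominate the first factor. We may assume that $\Gamma$ dominates it.

Let $(f,f')$ be a very general point of $\Gamma$. Near this point there is a flat isomorphism between the two local systems that respects the Hodge filtrations along $\Gamma$. Let $R\subseteq Q_0\oplus Q_0'$ be the image of the tangent space of $\Gamma$. For $(t,t')\in R$, the flat isomorphism intertwines the actions of $t$ and $t'$ on $H^{n,0}$. By \cite{Pe,Us}, $t=0$ if and only if $t'=0$. Moreover, $R$ surjects onto $Q_0$, and $\dim Q_0=\dim Q_0'$. So $R$ is the graph of an isomorphism. Since the image of \eqref{eq:product} spans $Q_\kappa$, the Hodge products of $X$ and $X'$ are isomorphic.

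The tangent space of $\Gamma$ contains $\fg f\oplus\fg f'$. Therefore $\dim\Gamma=\dim U+g$, and $\Gamma$ also dominates the second factor. By Proposition \ref{prop:adm}, both $X$ and $X'$ are admissible, and $\Pic X$ is generated by $\O_X(1)$. Theorem \ref{theo:var} gives $(f,f')\in O$.

Thus the constructible set $\Gamma\setminus O$ has dimension less than $\dim U+g$. Its nonempty fibers over the first factor contain a $G$--orbit, so they have dimension at least $g$. Hence it does not dominate the first factor.
\end{proof}

\begin{corollary}\label{cor:main}
Let $n\geq 2$. Generic Torelli holds in dimension $n$
\begin{enumerate}
\item for every type with $d_1\geq D_n$;
\item for all but finitely many types with $d_c>n2^{n-1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we have $\|\bd\|_n\geq d_1\geq D_n$. In (2) we have $\|\bd\|_n=\sum d_l$, and only finitely many types have $\sum d_l<D_n$.
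\end{proof}

\section{Conclusions}

We have proved generic Torelli for complete intersections of dimension $n\geq 2$ and arbitrary codimension, under the single condition $\|\bd\|_n\geq D_n$. In each dimension, a possible exception is therefore obtained from one of finitely many lists of degrees by adding equations of degree at most $n2^{n-1}$. For surfaces, the added equations are quadrics, cubics and quartics.

Our argument does not decide these remaining types. The obstacle is that Lemma \ref{lemma:defect} gives no information for $j>d_1$, whereas Proposition \ref{prop:descent} needs steps $j>n2^{n-1}$ to reach degrees below $3s/4$. A good bound for the failure of $A$--linearity of $\phi_z$ in these longer steps would give generic Torelli for all but finitely many types in each dimension. It would also be interesting to find the smallest possible value of $D_n$, starting with $n=2$.

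\end{document}
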